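\documentclass[10pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\br}[1]{\langle #1\rangle}
\allowdisplaybreaks

\begin{document}

\title[The tail temperature of the Boltzmann equation]
{The tail temperature of the Boltzmann equation\\ and sharp ill-posedness in the exponential class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Solutions of the Boltzmann equation are known to lie between two Maxwellians with unrelated temperatures. For hard spheres and variable hard spheres on the three-dimensional torus, we prove that the two temperatures agree: at positive times, $-|v|^{-2}\log f(t,x,v)$ has a limit as $|v|\to\infty$ which depends neither on the position nor on the direction of $v$. No smallness is assumed. The limit is continuous and monotone in time, and we compute it for short times and in the fluid limit. We then classify all weights $\br v^{k}e^{\alpha|v|^\beta}$, $k\ge0$, that the equation propagates without loss. The Gaussian weight is not one of them: the Boltzmann equation is ill-posed in the Gaussian class by the same two mechanisms as the BGK model. The thresholds are different on the torus and in the whole space, and we determine the optimal rate at which the Gaussian exponent is lost.
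\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Boltzmann equation in the exponential class}
Let $\Omega$ be $\T^3=\R^3/\mathbb Z^3$ or $\R^3$, and fix $0<\kappa\le1$. We study
\begin{equation}\label{B}
\cT f:=\partial_tf+v\cdot\nabla_xf=Q^+(f,f)-\nu[f]f,\qquad f(0)=f_0,\qquad (x,v)\in\Omega\times\R^3,
\end{equation}
where
\[
Q^+(f,g)(v)=\int_{\R^3}|v-v_*|^\kappa\,\E\big[f(v')g(v_*')\big]\,dv_*,\qquad
\nu[f](v)=\int_{\R^3}|v-v_*|^\kappa f(v_*)\,dv_*.
\]
Here $v',v_*'=\frac12(v+v_*)\pm\frac12|v-v_*|\sigma$, and $\E$ is the normalized average over $\sigma\in\mathbb S^2$. In the $\omega$-representation the kernel is a multiple of $|v-v_*|^\kappa|\cos\theta|$. The case $\kappa=1$ is the hard-sphere gas. Put
\[
m_{\alpha,\beta,k}(v)=\br v^{-k}e^{-\alpha|v|^\beta},\qquad \br v=(1+|v|^2)^{1/2},\qquad\alpha,\beta>0,\quad k\ge0.
\]
A \emph{solution} on $[0,T]$ is a continuous function $f\ge0$ which is bounded by a multiple of some $m_{\alpha,\beta,k}$ and satisfies \eqref{B} along every characteristic. Initial data are always continuous and nonnegative. Every datum below such a weight has a unique local solution (Proposition \ref{prop:exist}). Spatially homogeneous solutions are regarded as solutions on $\T^3$.

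Lee, Park and Yun \cite{LPY} showed that solutions of the BGK model can leave the class $f\lesssim m_{\alpha,\beta,k}$ instantly. Their data are obtained by deleting the slow particles, either uniformly in $x$ or from a ball that grows with $|x|$. They also proved that \eqref{B} preserves this class for a short time if $\frac23(1+\kappa)<\beta\le2$ and $k>4$, and that a Gaussian norm can diverge as $t\to\infty$. A boundary version of their ill-posedness result is in \cite{LPSY}. This raises two questions. What is the actual tail of a solution of the Boltzmann equation? How far does its difference from the BGK model go? We answer both for \eqref{B}.

\subsection{The tail temperature}
Define the Gaussian exponents
\[
a_1(t)=\sup\big\{b: e^{b|v|^2}f(t)\in L^1_{x,v}\big\},\qquad
a_\infty(t)=\sup\big\{b: e^{b|v|^2}f(t)\in L^\infty_{x,v}\big\}.
\]
On the torus $a_\infty\le a_1$. Equality holds initially, for example, if $f_0$ has bounded velocity support, if it is a local Maxwellian with continuous fields and positive density and temperature, or if it is comparable to some $m_{\alpha,2,k}$ at large velocities.

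\begin{theorem}[matching Maxwellian bounds]\label{thm:tail}
Let $f$ be a solution on $[0,T]\times\T^3$ with $f_0\not\equiv0$ and $a_\infty(0)>0$. For $0<t\le T$,
\begin{equation}\label{min}
0<a_\infty(t)=\min\{a_\infty(0),a_1(t)\}<\infty .
\end{equation}
Moreover,
\begin{equation}\label{limit}
\lim_{|v|\to\infty}\ \sup_{x\in\T^3}\ \bigg|\frac{\log f(t,x,v)}{|v|^2}+a_1(t)\bigg|=0
\end{equation}
if and only if $a_1(t)\le a_\infty(0)$. In particular, if $a_1(0)=a_\infty(0)$, then \eqref{limit} holds for all $t\in(0,T]$, and $a:=a_1=a_\infty$ is a continuous nonincreasing function from $[0,T]$ to $(0,\infty]$.
\end{theorem}

Thus, for every $\eta>0$,
\[
c_{\eta,t}\,e^{-(a(t)+\eta)|v|^2}\le f(t,x,v)\le C_{\eta,t}\,e^{-(a(t)-\eta)|v|^2}\qquad\text{on }\T^3\times\R^3 .
\]
However far the gas is from equilibrium, its fast particles have a single temperature $1/(2a(t))$, common to the whole torus. The only obstruction is the presence of thin spikes in $f_0$, which survive among the particles that have not collided.

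\subsection{Two ill-posedness scenarios and the sharp thresholds}
We call \eqref{B} \emph{well-posed in the class} $m=m_{\alpha,\beta,k}$ if, for every $f_0\le Am$, there are $T,A'>0$ such that $f\le A'm$ on $[0,T]$.

\begin{theorem}[classification]\label{thm:class}
Let $\alpha,\beta>0$ and $k\ge0$.
\begin{enumerate}
\item If $\beta<2$, then \eqref{B} is well-posed in the class $m_{\alpha,\beta,k}$ on $\T^3$ and on $\R^3$.
\item If $\beta=2$, it is well-posed on $\T^3$ if and only if $k>0$, and on $\R^3$ if and only if $k\ge\kappa$.
\item If $\beta>2$, no nonzero solution belongs to the class at any positive time.
\end{enumerate}
\end{theorem}

In the ill-posed cases of (2) the exponent $\alpha$ itself is lost, at the following rate.

\begin{theorem}[optimal loss of the Gaussian exponent]\label{thm:rate}
Let $0\le k<\kappa$, $p=\kappa-k$ and $m=m_{\alpha,2,k}$.
\begin{enumerate}
\item If $f_0\le Am$, then $f(t)\le 2A\,m\,e^{C(At)^{2/p}|v|^2}$ whenever $At\le c$. The constants $c,C>0$ depend only on $k$, $\kappa$ and a lower bound for $\alpha$.
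\item \emph{(Homogeneous mechanism.)} Let $k=0$, and let $f_0=f_0(v)\le Am$ satisfy
\[
\liminf_{|v|\to\infty}\frac{f_0(v)}{m(v)}>\frac{\int f_0\,dv}{\int m\,dv}.
\]
Then there is $c>0$ such that, for every sufficiently small $t>0$,
\begin{equation}\label{loss}
f(t,x,v)\ge e^{-(\alpha-ct^{2/p})|v|^2}\qquad\text{for all sufficiently large }|v| .
\end{equation}
\item \emph{(Inhomogeneous mechanism.)} Let $\Omega=\R^3$ and $f_0=A\,m(v)\,\zeta(x/\br v)$, where $A>0$ and $\zeta\ge0$ is smooth, supported in $B(0,2)$, and equal to $1$ on $B(0,1)$. Then there is $c>0$ such that, for every sufficiently small $t>0$, \eqref{loss} holds uniformly for $x$ in some unit ball.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (2) applies to every $f_0\le m$, $f_0\not\equiv m$, which equals $m$ outside a compact set. So removing any amount of slow particles from a Maxwellian makes its tail hotter at once. In (2) and (3), every mixed Lebesgue norm of $f(t)/m$ is infinite for small $t>0$. The classical local theory in Gaussian norms lets the exponent decrease linearly in time \cite{Lanford,Ukai}. For hard spheres we see that a decrease cannot be avoided, and that its true order is $t^2$. There is no conflict with \cite{LPY}, where $k>4$.
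\end{remark}

\subsection{Comparison with the BGK model}
Consider a solution of the BGK model $\cT f=\mathcal M(f)-f$ on $\T^3$ with continuous macroscopic fields and positive density and temperature $\theta$. Duhamel's formula gives
\begin{equation}\label{BGK}
a_1(t)=\min\Big\{a_1(0),\frac1{2\Theta(t)}\Big\}\quad(t>0),\qquad \Theta(t):=\max_{[0,t]\times\T^3}\theta .
\end{equation}
The exponent can therefore jump at $t=0$, whereas in Theorem \ref{thm:tail} it is continuous. The next theorem describes its evolution and shows that \eqref{BGK} is recovered in the fluid limit.

\begin{theorem}[evolution of the tail temperature]\label{thm:evol}
Let $\Omega=\T^3$.
\begin{enumerate}
\item Suppose that $f_0=0$ for $|v|\ge R$ and that $f_0(x_0,\cdot)>0$ on $B(0,R)$ for some $x_0$. Then
\[
a(t)\sim R^{-2}\log(1/t)\qquad\text{as }t\downarrow0 .
\]
\item Let $f_0$ be homogeneous, with temperature $\theta>0$ and $a_\infty(0)>0$. For every $\alpha>1/(2\theta)$, we have $a_1(t)<\alpha$ after a finite time.
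\item Let $\mu=e^{-|v|^2/2}$ and $\alpha,t>0$. There are nonnegative $\phi\in C_c^\infty(\R^3_v)$, arbitrarily small in the Schwartz topology, such that $a_1(t)<\alpha$ for the datum $\mu+\phi$.
\item Let $f^\varepsilon/\varepsilon$ be solutions on $[0,T]$, so that $\varepsilon$ is the Knudsen number of $f^\varepsilon$. Suppose that, as $\varepsilon\to0$, $f^\varepsilon$ converges uniformly on compact subsets of $[0,T]\times\T^3\times\R^3$ to a local Maxwellian with continuous fields $\rho>0$, $u$, $\theta>0$. Suppose also that $\sup_\varepsilon f^\varepsilon(0)\le C_be^{-b|v|^2}$ for every $b<1/(2\Theta(0))$. Then both exponents of $f^\varepsilon(t)$ tend to $1/(2\Theta(t))$, for each $0<t\le T$.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (2) replaces the divergence as $t\to\infty$ in \cite[Theorem 6.1]{LPY} by divergence in finite time. By (3), smooth and compactly supported perturbations of equilibrium can leave the linearization space $L^2(\mu^{-1}dv)$ in an arbitrarily short time. The convergence assumed in (4) is of the kind provided by the Hilbert expansion \cite{Caflisch,GJJ}. We make no claim about global existence for large inhomogeneous data: Theorem \ref{thm:tail} holds for as long as the solution exists.
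\end{remark}

Lower bounds for the Boltzmann equation begin with Carleman \cite{Carleman}. A Maxwellian lower bound was proved by Pulvirenti and Wennberg \cite{PW} in the homogeneous case, by Mouhot \cite{Mouhot} on the torus, and by Briant \cite{Briant} in convex domains and in the presence of vacuum. See \cite{IMS} for the equation without cutoff. On the other side, Bobylev \cite{Bobylev97} propagated Gaussian moments, and Gamba, Panferov and Villani \cite{GPV} proved pointwise Maxwellian upper bounds. Recent pointwise decay estimates for inhomogeneous solutions are in \cite{GHS}. The Maxwellian upper and lower bounds come from different arguments and have different exponents. The tail temperature, defined through moments, is due to Bobylev. For homogeneous Maxwell molecules he studied its growth, and the exit from $L^2(\mu^{-1})$, by the Fourier transform \cite{Bobylev88}. We know of no earlier matching bounds for hard potentials, even in the homogeneous case.

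Two arguments give the sharp lower bound. The first is a form of the Carleman--Pulvirenti--Wennberg spreading in which Gaussians on energy shells replace constants on balls. It yields a supermultiplicative inequality with no loss in the exponent. The second uses that a particle turned through an angle $\psi$ by $n$ collisions with particles at rest keeps the fraction $\cos^n(\psi/n)\to1$ of its speed. Thus a fast particle can be sent in any direction, and to any place, at a cost $e^{-o(|v|^2)}$.

The other tools are adapted from earlier work. They are the absorption of the gain term by the loss term \cite{Carleman,Arkeryd}, comparison with a frozen collision frequency \cite{KS,GPV}, travelling Gaussian barriers \cite{IS}, the iterated Duhamel formula \cite{Guo}, and Fourier analysis of free paths on the torus \cite{BGW}. The data in Theorem \ref{thm:rate} are modelled on those of \cite{LPY}.

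\medskip
\noindent\textbf{Organization.} Section 2 contains the collision estimates and the well-posedness theory. Section 3 gives the technical lemmas for lower bounds. The ill-posedness results are proved in Section 4, Theorem \ref{thm:tail} in Section 5, and Theorem \ref{thm:evol} in Section 6.

\section{Well-posedness theory in the exponential class}

\subsection{Estimates for the gain term}
The form $Q^+$ is symmetric, and it is monotone on nonnegative functions. Carleman's representation is
\begin{equation}\label{carl}
Q^+(f,g)(v)=\frac1\pi\int_{\R^3}\frac{f(z)}{|z-v|}\int_{\Pi_{v,z}}|z-z_*|^{\kappa-1}g(z_*)\,dz_*\,dz,
\end{equation}
where $\Pi_{v,z}$ is the plane through $v$ orthogonal to $z-v$. In these variables $v_*=z+z_*-v$. Write $u=v-v_*$. Since $v'$ and $v'_*$ are uniformly distributed on a sphere of radius $|u|/2$, we have the following facts.
\begin{itemize}
\item[(S1)] For a unit vector $n$, the variable $n\cdot v'$ is uniform on an interval of length $|u|$.
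\item[(S2)] If $|v_*|<|v|$, then $|v'|^2$ is uniform on an interval $I$ with $[|v_*|^2,|v|^2]\subset I\subset[0,|v|^2+|v_*|^2]$.
\item[(S3)] $\E|v'|^{-l}\le(2/|u|)^l$ for $0\le l\le1$, by Newton's theorem and Jensen's inequality.
\end{itemize}
Every solution has $\nu[f]\le C\br v^\kappa$. Hence
\begin{equation}\label{free}
f(t,x+(t-s)v,v)\ge e^{-C(t-s)\br v^\kappa}f(s,x,v),\qquad s\le t,
\end{equation}
and both $a_1$ and $a_\infty$ are nonincreasing.

\begin{lemma}\label{lem:gauss}
For $m=m_{\alpha,2,k}$ we have $Q^+(m,m)\le C\br v^{(\kappa-k)_+}m$, with $C$ uniform for $\alpha$ bounded away from $0$.
\end{lemma}

\begin{proof}
One of $|v'|,|v_*'|$ is at least $|v|/\sqrt2$. By conservation of energy,
\begin{equation}\label{prod}
m(v')m(v_*')\le C\,m(v)\,e^{-\alpha|v_*|^2}\big(\br{v'}^{-k}+\br{v_*'}^{-k}\big).
\end{equation}
Now apply (S3) with $l=\min\{k,\kappa\}$ and integrate in $v_*$.
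\end{proof}

\begin{lemma}\label{lem:stretch}
Let $\beta<2$, $m=m_{\alpha,\beta,k}$, $\tilde m=m^{1/2}$ and $0\le g\le Am$. Then
\[
Q^+(m,m)\le C\br v^{(\kappa-\beta)_+}m,\qquad
Q^+(g,g)\le(\nu[g]+CA)Am,\qquad
4Q^+(g,\tilde m)\le(\nu[g]+CA)\tilde m .
\]
\end{lemma}

\begin{proof}
Only large $|v|$ matter. Let $S=|v|^{(2-\beta)/4}$, and denote by subscripts $\le$ and $>$ the restrictions to speeds at most $S$ and above $S$. For $|z|\le S$, the distance $d$ from the origin to $\Pi_{v,z}$ satisfies
\[
|v|^2\ge d^2=|v|^2-\frac{|v\times z|^2}{|v-z|^2}\ge|v|^2-4S^2 .
\]
Hence $m(d)\le Cm(v)$, and $\int_{\Pi_{v,z}}m=2\pi\int_d^\infty r\,m(r)\,dr\le C|v|^{2-\beta}m(v)$. Since $|z-z_*|\ge|z-v|\ge|v|/2$, \eqref{carl} gives
\begin{equation}\label{slow}
Q^+(g_\le,m)\le C|v|^{\kappa-\beta}m\int g_\le\le C|v|^{-\beta}\nu[g]\,m .
\end{equation}
For $x\ge y\ge0$, concavity gives $(x+y)^{\beta/2}\le x^{\beta/2}+\frac\beta2y^{\beta/2}$. If both speeds exceed $S$, then
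\[
|v'|^\beta+|v_*'|^\beta\ge(|v|^2+|v_*|^2)^{\beta/2}+(1-\beta/2)S^\beta,
\]
and therefore
\begin{equation}\label{fast}
Q^+(m_>,m_>)\le C|v|^4e^{-\alpha|v|^\beta-cS^\beta}\le Cm .
\end{equation}
The first two claims follow from $Q^+(g,g)\le2AQ^+(g_\le,m)+A^2Q^+(m_>,m_>)$.

For the third claim, use \eqref{slow} and \eqref{fast} with the weight $\tilde m$. It remains to bound $Q^+(g,\tilde m_\le)$. There the argument of $g$ has modulus at least $|v|/2$. So this term is at most $A\tilde m(v/2)\,Q^+(\tilde m,\tilde m)\le CA\tilde m$.
\end{proof}

\subsection{Existence and comparison}

\begin{proposition}\label{prop:exist}
Let $\beta<2$, $m=m_{\alpha,\beta,k}$ and $f_0\le A_0m$. There is a solution with $f\le2A_0m$ on an interval depending only on $A_0$ and $m$, and solutions are unique. Moreover, suppose that $F\ge0$ is bounded by a Gaussian in $v$ on $[0,T]$, and that
\begin{equation}\label{super}
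f_0\le F(0),\qquad \cT F\ge Q^+(F,F).
\end{equation}
Then the solution exists on $[0,T]$ and $f\le F$.
\end{proposition}

\begin{proof}
Let $f=\Phi g$ solve $\cT f+\nu[g]f=Q^+(g,g)$, $f(0)=f_0$. Let $A'=CA^2$, $A(0)=A_0$. By Lemma \ref{lem:stretch}, $\Phi$ preserves the set of continuous $g$ with $0\le g\le A(t)m$. For $f_i=\Phi g_i$, with bars denoting averages over $i=1,2$,
\[
\big(\cT+\nu[\bar g]\big)(f_1-f_2)=2Q^+(\bar g,g_1-g_2)-\nu[g_1-g_2]\,\bar f .
\]
Put $\|g\|=\sup|g|/\tilde m$. The right side is bounded in absolute value by $(\frac12\nu[\bar g]+C)\tilde m\|g_1-g_2\|$. Integration along characteristics gives $\|f_1-f_2\|\le(\frac12+CT)\|g_1-g_2\|$. This proves existence. It also proves uniqueness, since any two solutions lie below a common weight with $\beta<2$.

Under \eqref{super}, all iterates $\Phi^n0$ lie below $F$, and so does their limit. The construction can then be repeated with a fixed time step.
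\end{proof}

\begin{lemma}\label{lem:comp}
Let $F_1,F_2\ge0$, and let $\nu\ge0$ be continuous. Assume either that $F_1,F_2$ are bounded by a Gaussian, or that $\nu\ge c\br v^\kappa$ and $F_1,F_2\le Cm_{\alpha,\beta,k}$. Suppose that $F_1\le F_2$ initially and for $|v|<R$, where $R\ge0$, and that for $|v|\ge R$
\[
\cT F_1+\nu F_1\le Q^+(F_1,F_1),\qquad \cT F_2+\nu F_2\ge Q^+(F_2,F_2).
\]
Then $F_1\le F_2$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:gauss} with $k=\kappa$, or by Lemma \ref{lem:stretch}, there is a weight $m$ with $F_i\le Cm$ and $Q^+(m,F_1+F_2)\le(\frac12\nu+C)m$. Let $K$ be the supremum of $(F_1-F_2)_+/m$ over $[0,t]$. For $|v|\ge R$,
\[
(\cT+\nu)(F_1-F_2)\le Q^+(F_1-F_2,F_1+F_2)\le K(\tfrac12\nu+C)m .
\]
Thus $K\le(\frac12+Ct)K$. So $K=0$ for small $t$, and we repeat the argument.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:rate} (1)}]
Fix $t$. For $0\le s\le t$ let $F(s,v)=A\,2^{s/t}m(v)e^{\epsilon s|v|^2/t}$, with $\epsilon\le\alpha/2$. By Lemma \ref{lem:gauss}, \eqref{super} holds provided that $\log2+\epsilon|v|^2\ge CAt\br v^p$ for all $v$. By Young's inequality this is true when $At$ is small and $\epsilon=C'(At)^{2/p}$.
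\end{proof}

\subsection{The positive statements of Theorem \ref{thm:class}}
Part (1) is Proposition \ref{prop:exist}. If $\beta=2$ and $k\ge\kappa$, then Lemma \ref{lem:gauss} shows that $F=A(t)m$ with $A'=CA^2$ satisfies \eqref{super}. It remains to treat $\Omega=\T^3$ and $m=m_{\alpha,2,k}$ with $0<k<\kappa$. Here we use that most fast particles must cross the region occupied by the gas.

Let $0\not\equiv f_0\le Am$. On a short interval $[0,t_0]$, the solution is bounded by a wider Gaussian and is bounded below on a fixed ball in phase space. So $\nu[f]\ge\chi(x)\br v^\kappa$ for a smooth $\chi\ge0$ with mean $\hat\chi_0>0$. Choose a nonempty finite set $\Lambda\subset\mathbb Z^3\setminus\{0\}$ such that $\sum_{n\notin\Lambda\cup\{0\}}|\hat\chi_n|\le\hat\chi_0/2$, and put
\[
\omega(v)=\min\Big\{\br v^\kappa,\ \min_{n\in\Lambda}|n\cdot v|\Big\}.
\]
Integrating the Fourier series of $\chi$ along a line, we get
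\begin{equation}\label{damp}
\int_s^t\nu[f](\tau,x+\tau v,v)\,d\tau\ge\omega(v)\int_s^t\chi(x+\tau v)\,d\tau\ge\tfrac12\hat\chi_0\,\omega(v)(t-s)-C .
\end{equation}
Let $f^0=0$ and $\cT f^{n+1}+\nu[f]f^{n+1}=Q^+(f^n,f^n)$, $f^{n+1}(0)=f_0$. The sequence increases and stays below $f$. Its limit is $f$ by Lemma \ref{lem:comp}. For $T\le\min\{t_0,1\}$ define
\[
\|g\|_*=\sup_v\frac1{m(v)}\Big(\sup_{t\le T,\,x}g+\omega(v)\int_0^T\sup_xg\,dt\Big).
\]
Duhamel's formula and \eqref{damp} give
\[
\|f^{n+1}\|_*\le CA+C\|f^n\|_*^2\,\sup_v\frac{Q^+(m\psi,m)}{m},\qquad\psi=\min\{T,1/\omega\}.
\]
Let $q=1/(1-k)>1$. By (S1), $\E\min\{T,|n\cdot v'|^{-1}\}^q\le CT^{q-1}/|u|$. Also $\min\{T,\br{v'}^{-\kappa}\}\le T^{k/\kappa}|v'|^{k-\kappa}$, and $q(\kappa-k)\le1$. With (S3) this yields
\[
\big(\E\,\psi(v')^q\big)^{1/q}\le CT^k\big(|u|^{k-1}+|u|^{k-\kappa}\big).
\]
By (S3) again, the last factor in \eqref{prod} has $L^{1/k}(\mathbb S^2)$ norm at most $C|u|^{-k}$. H\"older's inequality now gives
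\[
\frac{Q^+(m\psi,m)}m\le CT^k\int\big(|u|^{\kappa-1}+1\big)e^{-\alpha|v_*|^2}dv_*\le CT^k .
\]
For small $T$ the norms $\|f^n\|_*$ are therefore bounded, and $f\le A'm$ on $[0,T]$.\qed

\section{Technical lemmas for lower bounds}

Functions on $\T^3$ are viewed as periodic functions on $\R^3$, so spatial balls may have any radius. The first lemma builds one particle of energy about $jV^2$ from $j$ particles of energy about $V^2$.

\begin{lemma}[energy cascade]\label{lem:cascade}
There is an absolute constant $c_*>0$ with the following property. Let $b,h,r,\lambda>0$, $0<\eta\le1$ and $V\ge2/\sqrt\eta$. Suppose that a solution satisfies, on $[t-h,t]\times B(x_0,r+4hV)$,
\begin{align}
hV^\kappa\,\nu[f]&\le|v|^\kappa&&\text{for }|v|\ge V,\label{H1}\\
f&\ge\lambda e^{-b|v|^2}&&\text{for }V^2\le|v|^2\le(1+3\eta)V^2.\label{H2}
\end{align}
Put $y=c_*\eta e^{-b}hV^\kappa\lambda$. Then, for every integer $j\ge1$ and $x\in B(x_0,r)$,
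\[
hV^\kappa f(t,x,v)\ge y^j\,e^{-b|v|^2}\qquad\text{if}\quad j(1+\eta)\le|v|^2/V^2\le j(1+2\eta).
\]
These shells cover all sufficiently large velocities.
\end{lemma}

\begin{proof}
Define
\[
J_j=[\,j(1+\eta)-\eta,\ j(1+2\eta)+\eta\,]\subset[1,4j],\qquad
D_j=[t-hj^{-2},t]\times B(x_0,r+4hVj^{-3/2}).
\]
We find $\lambda_j$ such that $f\ge\lambda_je^{-b|v|^2}$ on $D_j$ for $|v|^2/V^2\in J_j$. By \eqref{H2} we may take $\lambda_1=\lambda$. For $j\ge2$ let $j_1=\lfloor j/2\rfloor$ and $j_2=\lceil j/2\rceil$. Then $j_1,j_2\le2j/3$ and $j_1j_2\ge2j^2/9$.

Let $|v|^2/V^2\in J_j$ and $|v_*|\le1$, and put $e=(|v|^2+|v_*|^2)/V^2\le5j$. The number $e$ lies in $J_{j_1}+J_{j_2}$, at distance at least $\eta/2$ from its endpoints. Both intervals have length at least $3\eta$. Hence $J_{j_1}\cap(e-J_{j_2})$ has length at least $\eta/2$, and it lies in $[1,e-1]$. By (S2), a proportion at least $\eta/(10j)$ of all $\sigma$ gives $|v'|^2/V^2\in J_{j_1}$ and $|v_*'|^2/V^2\in J_{j_2}$. Thus
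\[
Q^+(f,f)(v)\ge c\,\eta e^{-b}V^\kappa j^{-1}\lambda_{j_1}\lambda_{j_2}\,e^{-b|v|^2}\qquad\text{on }D_{j_1}\cap D_{j_2}.
\]
Follow the characteristic with velocity $v$ backwards from a point of $D_j$ for the time $hj^{-2}$. It moves by at most $2hVj^{-3/2}$. Since $2\le(3/2)^2$ and $6\le4(3/2)^{3/2}$, it stays in $D_{j_1}\cap D_{j_2}$. By \eqref{H1}, the integral of $\nu[f]$ along it is at most $1$. So we may take
\[
\lambda_j=\Gamma j^{-3}\lambda_{j_1}\lambda_{j_2},\qquad\Gamma=c\,\eta e^{-b}hV^\kappa,
\]
with an absolute constant $c\le1$. The numbers $y_j=(2/9)^3\Gamma j^{-3}\lambda_j$ satisfy $y_j\ge y_{j_1}y_{j_2}$. Therefore $hV^\kappa\lambda_j\ge y_j\ge y_1^j$, which is the claim with $c_*=(2/9)^3c$.
\end{proof}

We also need a Maxwellian lower bound with an unspecified exponent. This is essentially known \cite{PW,Mouhot,Briant}, and we include the short argument.

\begin{lemma}\label{lem:pos}
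Let $f$ be a solution on $[0,T]\times\Omega$.
\begin{enumerate}
\item Suppose that $s<T$ and $f(s,x_0,\cdot)>0$ on $\overline B(v_0,\varrho)$. For $n\ge0$ and $1<\ell<\sqrt2$, there are $c,r>0$ such that $f(s+h)\ge c\,h^{2^n-1}$ on $B(x_0,r)\times\overline B(v_0,\ell^n\varrho)$ for all small $h>0$.
\item If $f_0\not\equiv0$, then on every compact subset of $(0,T]\times\Omega$ we have $f\ge c\,e^{-b_0|v|^2}$ for all $v$, with some $c,b_0>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a ball $B$, the function $Q^+(\one_B,\one_B)$ is bounded below by a positive constant on the closed concentric ball with $\ell$ times the radius \cite{Carleman,PW}. Part (1) follows from Duhamel's formula by induction on $n$. The case $n=0$ is continuity.

Suppose $f_0(x_0,v_0)>0$, and fix $(t,x,v)$ with $t>0$. Let $s=t/2$ and $x_1=x-sv$. By (1), $f(h,x_0,w)>0$ for $w=(x_1-x_0)/(s-h)$ and small $h$. By \eqref{free}, $f(s,x_1,w)>0$. By (1) again, $f(s+h,x_1+hv,v)>0$ for small $h$, and then $f(t,x,v)>0$. So $f$ has a positive minimum on every compact subset of $(0,T]\times\Omega\times\R^3$. Lemma \ref{lem:cascade} with $b=\eta=1$, $V=2$ and small $h$ now gives (2).
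\end{proof}

\section{Ill-posedness theory in the Gaussian class}

We use Lemma \ref{lem:cascade} with $b=\alpha$ and $\eta=r=1$. If $\log y\ge1$, its conclusion implies
\begin{equation}\label{gain}
f(t,x,v)\ge\exp\Big(-\Big(\alpha-\frac1{4V^2}\Big)|v|^2\Big)\qquad\text{for $x\in B(x_0,1)$ and all large $|v|$},
\end{equation}
because $j\ge|v|^2/(3V^2)$. To prove \eqref{loss}, it is therefore enough to reach $\log y\ge1$ with $V=(K/t)^{1/p}$ and $K$ independent of $t$.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:rate} (2)}]
Let $\rho=\int f_0$ and $\rho_m=\int m$. Choose $\vartheta_1>\vartheta>\rho/\rho_m$ and $R_0$ such that $f_0\ge\vartheta_1m$ for $|v|\ge R_0$. Put
\[
\gamma=\tfrac12(\vartheta\rho_m-\rho),\qquad F_1(t,v)=\vartheta\,m(v)\,e^{\gamma t|v|^\kappa}\one_{|v|\ge R_0}.
\]
We have $|v'|^\kappa+|v_*'|^\kappa\ge|v|^\kappa$. By (S2) and dominated convergence, as $|v|\to\infty$,
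\[
Q^+(F_1,F_1)\ge\vartheta F_1\int|u|^\kappa m(v_*)\,\E\one_{\{|v'|,|v_*'|\ge R_0\}}\,dv_*=\big(\vartheta\rho_m-o(1)\big)|v|^\kappa F_1 .
\]
Conservation of mass gives $\nu[f]\le\rho|v|^\kappa+C$. So $\partial_tF_1+\nu[f]F_1\le Q^+(F_1,F_1)$ for $|v|\ge R$, if $R$ is large. For $|v|<R$ and small times, $F_1\le f$ by \eqref{free}. Lemma \ref{lem:comp} gives $F_1\le f$ on a fixed interval $[0,t_0]$.

Let $V^\kappa=K/t$ and $h=c_1V^{-\kappa}$, where $c_1>0$ is so small that \eqref{H1} holds. If $K\ge2c_1$, then $h\le t/2$, and \eqref{H2} holds for small $t$ with $\lambda=\vartheta e^{\gamma K/2}$. For large $K$ we get $\log y\ge1$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:rate} (3)}]
Let $\tilde m=m_{\alpha/2,2,\kappa}$. Since $|x|\le2\br v$ on the support of $f_0$, we have $f_0\le C\tilde m\,e^{-\alpha|x|^2/16}$. The function $|x-tv|^2$ is constant along characteristics and is a collision invariant. By Lemma \ref{lem:gauss}, $F=C(t)\,\tilde m\,e^{-\alpha|x-tv|^2/16}$ satisfies \eqref{super} on a short interval for a suitable $C(t)$. On this interval,
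\begin{equation}\label{thin}
\nu[f](s,x,v)\le Ce^{-c|x|^2}\br v^\kappa .
\end{equation}
Let $V=(K/t)^{1/p}$, $h=t$ and $|x_0|=V/2$. For fixed $K$ and small $t$, every backward characteristic with speed at most $2V$ issued from $[0,t]\times B(x_0,1+4tV)$ stays in $V/4\le|x|\le V$. There $\nu[f]\le Ce^{-cV^2/16}\br v^\kappa$ by \eqref{thin}, and $f_0=Am$ for $|v|\ge V$. Hence \eqref{H1} holds, and \eqref{H2} holds with $\lambda=cAV^{-k}$. Thus $y=c'tV^{\kappa-k}=c'K$, with $c'$ independent of $K$ and $t$. We choose $K$ so that $\log y\ge1$.
\end{proof}

These two examples give the negative statements in Theorem \ref{thm:class} (2). Theorem \ref{thm:class} (3) follows from Lemma \ref{lem:pos} (2). The proofs of Theorems \ref{thm:class} and \ref{thm:rate} are complete.

\section{Existence of the tail temperature}

From now on $\Omega=\T^3$. We write
\[
\mathsf S_V(g)=\int_{\T^3}\int_{V\le|v|\le V+1}g\,dv\,dx .
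\]
If $b>a_1(s)$, then $\mathsf S_V(f(s))\ge e^{-bV^2}$ for arbitrarily large $V$. Theorem \ref{thm:tail} follows from the next two propositions.

\begin{proposition}\label{prop:upper}
Under the assumptions of Theorem \ref{thm:tail}, \eqref{min} holds.
\end{proposition}

\begin{proposition}[one shell determines the whole tail]\label{prop:seed}
Given $b,\eta,b_0,C_0>0$, there are $\epsilon\in(0,\eta]$ and $V_0$ with the following property. Let $V\ge V_0$ and $e^{-\epsilon V^2}\le h\le1$. Suppose that a solution satisfies
\begin{equation}\label{back}
f\ge C_0^{-1}e^{-b_0|v|^2},\qquad\nu[f]\le C_0\br v^\kappa\qquad\text{on }[s,s+h]\times\T^3\times\R^3,
\end{equation}
and that $\mathsf S_V(f(s))\ge e^{-bV^2}$. Then there is a ball $D$ of radius $\epsilon hV$ such that
\[
\inf_{x\in D}f(s+h,x,v)\ge e^{-(b+\eta)|v|^2}\qquad\text{for all sufficiently large }|v| .
\]
In particular, $a_1(s+h)\le b+\eta$.
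\end{proposition}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:tail}}]
If \eqref{limit} holds, then $a_1(t)=a_\infty(t)\le a_\infty(0)$. Conversely, assume $a:=a_1(t)\le a_\infty(0)$. Proposition \ref{prop:upper} gives $a_\infty(t)=a$, which is the upper bound in \eqref{limit}. By Lemma \ref{lem:pos}, the bounds \eqref{back} hold on $[t/2,t]$.

We first show that $a_1$ is continuous from the left at $t$. Otherwise there is $\eta>0$ such that $a_1(s)>a+2\eta$ for all $s<t$. Take $\epsilon$ from Proposition \ref{prop:seed} with $b=a+\eta$. By \eqref{free}, Lemma \ref{lem:gauss} and $a_\infty(t)=a$,
\[
\sup_{s\le t}\mathsf S_V\big(Q^+(f,f)(s)\big)\le Ce^{-(a-\epsilon/3)V^2}.
\]
Choose a large $V$ with $\mathsf S_V(f(t))\ge e^{-(a+\epsilon/3)V^2}$, and let $h=e^{-\epsilon V^2}$. Integrating \eqref{B} over the shell, we obtain
\[
\mathsf S_V(f(t-2h))\ge e^{-(a+\epsilon/3)V^2}-2Ce^{-(a+2\epsilon/3)V^2}\ge e^{-bV^2}.
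\]
Proposition \ref{prop:seed} gives $a_1(t-h)\le a+2\eta$, a contradiction.

Now let $\eta>0$ be arbitrary. By left continuity there is a small $h>0$ with $a_1(t-h)<b:=a+\eta$. Keeping $h$ fixed, apply Proposition \ref{prop:seed} at $s=t-h$ with $V$ so large that $D$ covers the torus. This gives the lower bound in \eqref{limit}.

If $a_1(0)=a_\infty(0)$, then $a_1(t)\le a_\infty(0)$ for all $t$, so the above applies at every positive time. Right continuity of $a_\infty$, including at $t=0$, follows from Theorem \ref{thm:rate} (1) and uniqueness.
\end{proof}

\subsection{The proof of Proposition \ref{prop:upper}}
Lemma \ref{lem:pos} gives $a_1(t)<\infty$, and clearly $a_\infty(t)\le\min\{a_\infty(0),a_1(t)\}$.

\smallskip
\noindent\textit{(i) The exponent $a_\infty(t)$ is positive.}
By Theorem \ref{thm:rate} (1), this is true up to some $t_0>0$. Choose a weight $m=m_{\alpha,\beta,0}$ with $\beta<2$, and $A,\alpha_0>0$, such that $f\le\frac12Am$ on $[0,T]$ and $f(t_0)\le Am\,e^{-\alpha_0|v|^2}$. On $[t_0,T]$ we have $\nu[f]\ge c\br v^\kappa$ by Lemma \ref{lem:pos}. For $F_2=Am\,e^{-\epsilon|v|^2}$, Lemma \ref{lem:stretch} gives
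\[
Q^+(F_2,F_2)\le CA\br v^{(\kappa-\beta)_+}F_2\le\nu[f]F_2\qquad\text{for }|v|\ge R,
\]
with $R$ independent of $\epsilon$. Take $0<\epsilon\le\alpha_0$ with $\epsilon R^2\le\log2$. Then $f\le F_2$ on $[t_0,T]$ by Lemma \ref{lem:comp}.

\smallskip
\noindent\textit{(ii) The reverse inequality.}
Put $a=a_\infty(t)$, and suppose that $a+2d<\min\{a_\infty(0),a_1(t)\}$ for some $d>0$. Fix $0<\epsilon<\min\{a,d/200\}$ and define
\[
g=e^{(a-\epsilon)|v|^2}f,\qquad n_V(s,x)=\int_{|z|\ge V}g(s,x,z)\,dz .
\]
By \eqref{free}, uniformly for $s\le t$,
\begin{equation}\label{gb}
g(s)\le Ce^{-\epsilon|v|^2/2},\qquad g(0)\le Ce^{-2d|v|^2},\qquad\int_{\T^3}n_V(s,x)\,dx\le Ce^{-dV^2}.
\end{equation}
If $|v|\ge2V$, one of $|v'|,|v_*'|$ is at least $V$. In \eqref{carl} we have $|z-z_*|\ge|z_*-v|$, so the integral of $|z-z_*|^{\kappa-1}e^{-(a-\epsilon)|v_*|^2}$ over $\Pi_{v,z}$ is bounded uniformly in $v,z$. Since $g$ is bounded,
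\begin{equation}\label{Qn}
e^{(a-\epsilon)|v|^2}Q^+(f,f)(v)\le C\int_{|z|\ge V}\frac{g(z)}{|z-v|}\,dz\le Cn_V^{2/3}\qquad(|v|\ge2V).
\end{equation}
To estimate $n_{2V}$ for large $V$, use \eqref{gb} for $|z|>V^2$, and Duhamel's formula with \eqref{Qn} for $2V\le|z|\le V^2$:
\[
n_{2V}(s,x)\le Ce^{-dV^2}+C\int_0^s\int_{|z|\le V^2}n_V(s-\tau,x-\tau z)^{2/3}\,dz\,d\tau .
\]
The inner integral is at most $CV^6$. By the change of variables $z\mapsto x-\tau z$, Jensen's inequality and \eqref{gb}, it is also at most $C(V^2+\tau^{-1})^3e^{-2dV^2/3}$. Splitting the time integral at $\tau=e^{-dV^2/6}$, we get
\[
n_{2V}(s,x)\le CV^6e^{-dV^2/6}\qquad\text{for all $s\le t$ and $x\in\T^3$}.
\]
Finally, apply Duhamel's formula and \eqref{Qn} once more, with $2V$ in place of $V$ and $|v|=4V$. This gives $g(t,x,v)\le Ce^{-d|v|^2/200}$. Hence $a_\infty(t)\ge a-\epsilon+d/200>a$, a contradiction.\qed

\subsection{The proof of Proposition \ref{prop:seed}}
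Choose $0<\delta<\min\{\eta,1/10\}$ such that
\[
b':=\frac{b+2\delta}{(1-3\delta)^2}\le b+\eta,
\]
and then $n\ge8$ such that $\cos^{n+1}(2\pi/n)\ge1-\delta/2$. Put $\epsilon_1=\delta/(4(n+3))$ and $t=s+h$. We will have $\epsilon\le\epsilon_1$. All constants depend only on $b,\eta,b_0,C_0,\kappa$, and $V$ is large in terms of them.

\smallskip
\noindent\textit{(i) Chains of collisions.}
A \emph{step} of angle $\phi$ rotates a vector by $\phi$ in a plane containing it and multiplies it by $\cos\phi$. If $z_{i+1}$ arises from $z_i$ in this way, then
\begin{equation}\label{step}
z_{i+1}\cdot(z_i-z_{i+1})=0 .
\end{equation}
Let $|z_0|=1$, and fix $z_1$ obtained from $z_0$ by a step of angle $\pi/n$. Every $z$ with $1-3\delta\le|z|\le1-\delta$ can be reached from $z_1$ in $n+2$ steps. First turn to the direction of $z$ in $n$ equal steps, through a total angle in $[\pi,2\pi]$. The modulus is then at least $1-\delta/2$. Next correct the modulus by two steps of angles $\phi$ and $-\phi$, where $1-3\delta\le\cos^2\phi\le1-\delta/2$. In all these chains $|z_i|\le1$ and $|z_{i+1}-z_i|\ge d$, with $d=d(\delta,n)\in(0,1)$.

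Let $B_i=B(Vz_i,\varrho V)$ with $\varrho\le d/4$. By \eqref{step}, for $v\in B_{i+1}$ and $w\in B_i$, the plane $\Pi_{v,w}$ passes within $C\varrho V/d$ of the origin, with $C$ absolute. In \eqref{carl}, keep only the unit disc in this plane around its point nearest to the origin, and use \eqref{back}. If $\varrho$ is fixed small enough, then
\begin{equation}\label{link}
Q^+(f,f)(\tau,x,v)\ge e^{-\epsilon_1V^2}\int_{B_i}f(\tau,x,w)\,dw\qquad\text{for }v\in B_{i+1},\ \tau\in[s,t],\ x\in\T^3 .
\end{equation}
We set $\epsilon=\min\{\epsilon_1,\varrho/16\}$ and $h_1=\varrho h/8$.

\smallskip
\noindent\textit{(ii) From an integral bound to a pointwise bound.}
The shell $V\le|v|\le V+1$ is covered by $C\varrho^{-2}$ balls of the form $B_0$. By \eqref{free}, we can choose $z_0$ such that $n_0=\int_{B_0}f\,dv$ satisfies
\[
\int_{\T^3}n_0(\tau,x)\,dx\ge e^{-bV^2-CV}\qquad\text{for }\tau\in[s,t].
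\]
Averaging over the centre, we find a ball $D_0=B(y_0,\varrho hV/4)$ with
\[
\int_s^{s+h_1}\!\!\int_{D_0}n_0\,dx\,d\tau\ge h_1|D_0|\,e^{-bV^2-CV}.
\]
Put $x_0=y_0+hVz_1$. Let $\tau\in[s,s+h_1]$, $\tau'\in[t-h_1,t]$ and $x\in B(x_0,\varrho hV/4)$. The ball $x-(\tau'-\tau)B_1$ has its centre within $\varrho hV/2$ of $y_0$ and has radius at least $3\varrho hV/4$. So it contains $D_0$. Duhamel's formula, \eqref{link} and the change of variables $w\mapsto x-(\tau'-\tau)w$ give
\[
\int_{B_1}f(\tau',x,w)\,dw\ge e^{-\epsilon_1V^2-CV}h^{-3}\int_s^{s+h_1}\!\!\int_{D_0}n_0\ge h\,e^{-(b+\epsilon_1)V^2-CV}\ge e^{-(b+3\epsilon_1)V^2}.
\]

\smallskip
\noindent\textit{(iii) Spreading to all directions.}
For each of the remaining $n+2$ steps, apply \eqref{link} and Duhamel's formula over the time $h_1/(2(n+2))$. A lower bound for $\int_{B_i}f$ then gives a pointwise lower bound on $B_{i+1}$, at the cost of a factor $c\,h\,e^{-\epsilon_1V^2-CV}\ge e^{-3\epsilon_1V^2}$. As $|B_{i+1}|\ge1$, the same bound holds for $\int_{B_{i+1}}f$. All speeds are at most $2V$, so the spatial radius shrinks by at most $h_1V=\varrho hV/8$ in total. The point $x_0$ does not depend on the endpoint $z$ of the chain. Hence, on $[t-h_1/2,t]\times B(x_0,\varrho hV/8)$,
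\[
f\ge e^{-(b+\delta)V^2}\qquad\text{for }(1-3\delta)V\le|v|\le(1-\delta)V .
\]

\smallskip
\noindent\textit{(iv) Spreading to all large speeds.}
Let $V'=(1-3\delta)V$ and $h'=h/V^2$. Since $(1+3\delta)V'^2\le(1-\delta)^2V^2$, Lemma \ref{lem:cascade} applies with $(b',\delta,V',h')$ in place of $(b,\eta,V,h)$, with $r=\varrho hV/16$ and $\lambda=e^{\delta V^2}$. For large $V$ we have $h'V'^\kappa\le1$ and $y\ge cV^{-2}e^{(\delta-\epsilon)V^2}\ge1$. Therefore $f(t,x,v)\ge e^{-b'|v|^2}$ for $x\in B(x_0,\epsilon hV)$ and all large $|v|$.\qed

\section{Asymptotics of the tail temperature}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:evol}}]
(1) Let $A_0=\sup f_0$. For every $b\ge1$ we have $f_0\le A_0e^{bR^2}e^{-b|v|^2}$. Apply Theorem \ref{thm:rate} (1) with $k=0$ and $\alpha=b$, where $b$ is chosen so that $A_0e^{bR^2}t=c$. This gives $a(t)\ge R^{-2}\log(1/t)-C$ for small $t$.

Conversely, fix $R'<R$, $1<\ell<\sqrt2$ and $0<\eta\le1$. Put $V=\ell^nR'/\sqrt{1+3\eta}$, with $n$ so large that $V\ge2/\sqrt\eta$. By Lemma \ref{lem:pos} (1), for small $t$ the hypotheses of Lemma \ref{lem:cascade} hold near $x_0$ for any $b>0$, with $h=t/2$ and $\lambda=c\,t^{2^n-1}e^{bV^2}$. We have $y\ge1$ when $b(V^2-1)=2^n\log(1/t)+C$, and then $a(t)\le b$. Thus
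\[
\limsup_{t\downarrow0}\frac{a(t)}{\log(1/t)}\le\frac{2^n}{V^2-1}.
\]
Let $\ell\to\sqrt2$ and $R'\to R$, then $n\to\infty$, and then $\eta\to0$. The right side tends to $R^{-2}$.

\smallskip
(2) We use three known facts about homogeneous solutions with nonzero data below a Maxwellian. They are global and stay below a fixed Maxwellian \cite{GPV}. They stay above a fixed Maxwellian for $t\ge1$ \cite{PW}. They converge in $L^1$ to the Maxwellian $M$ with the same mass, momentum and energy \cite{Mouhot2}. So \eqref{back} holds on $[1,\infty)$ with fixed constants. Choose $b>1/(2\theta)$ and $\eta>0$ with $b+\eta<\alpha$. Fix $V\ge V_0$ with $\mathsf S_V(M)\ge2e^{-bV^2}$. Then $\mathsf S_V(f(s))\ge e^{-bV^2}$ for large $s$, and Proposition \ref{prop:seed} with $h=1$ gives $a_1(s+1)<\alpha$.

\smallskip
(3) Since $a_1$ is nonincreasing, we may assume $t\le1$. Let $b=\eta=\alpha/3$ and $\phi(v)=e^{-bV^2}\zeta(|v|-V)$, where $0\le\zeta\in C_c^\infty(\R)$ equals $1$ on $[0,1]$. Then $\phi\to0$ in the Schwartz space as $V\to\infty$. The solutions are global by \cite{GPV}. Conservation of mass and energy gives $\nu[f]\le C_0\br v^\kappa$ uniformly in $V$. Since $f_0\ge\mu$, \eqref{free} gives the rest of \eqref{back} on $[0,1]$, again uniformly in $V$. Proposition \ref{prop:seed} with $s=0$ and $h=t$ yields $a_1(t)\le2\alpha/3$ for all large $V$.

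\smallskip
(4) Let $\mathcal M$ be the limiting Maxwellian, and denote the exponents of $f^\varepsilon$ by $a_1^\varepsilon,a_\infty^\varepsilon$. Let $0<b<1/(2\Theta(t))$ and $m=m_{b,2,\kappa}$. Choose $A$ such that $\mathcal M\le\frac12Am$ on $[0,t]$ and $f^\varepsilon(0)\le Am$ for all $\varepsilon$. For small $\varepsilon$ we have $\nu[f^\varepsilon]\ge c\br v^\kappa$. By Lemma \ref{lem:gauss},
\[
Q^+(Am,Am)\le\nu[f^\varepsilon]Am\qquad\text{for }|v|\ge R,
\]
with $R$ independent of $\varepsilon$. For $|v|<R$ and small $\varepsilon$ we have $f^\varepsilon\le Am$ on $[0,t]$. Lemma \ref{lem:comp}, applied to $f^\varepsilon/\varepsilon$ and $Am/\varepsilon$, gives $f^\varepsilon\le Am$ on $[0,t]$ for all $v$. Hence $a_\infty^\varepsilon(t)\ge b$, and $\nu[f^\varepsilon]\le C\br v^\kappa$ uniformly for small $\varepsilon$.

Now let $b>1/(2\Theta(t))$. Choose $0<s\le t$ and $x_0$ with $\theta(s,x_0)>1/(2b)$. Given $K$, fix $V\ge2$ so large that $\mathcal M\ge2Ke^{-b|v|^2}$ for $V\le|v|\le2V$ in a neighbourhood of $(s,x_0)$. For small $\varepsilon$, Lemma \ref{lem:cascade} applies to $f^\varepsilon/\varepsilon$ at time $s$ with $\eta=1$, $h=c_1\varepsilon V^{-\kappa}$ and $\lambda=K/\varepsilon$. Here $c_1$ is chosen so that \eqref{H1} holds, and is independent of $K$, $V$ and $\varepsilon$. If $K$ is large, then $y=c_*c_1e^{-b}K\ge1$. Hence $a_1^\varepsilon(t)\le a_1^\varepsilon(s)\le b$. Since $a_\infty^\varepsilon\le a_1^\varepsilon$, both exponents converge to $1/(2\Theta(t))$.
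\end{proof}

\end{document}
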